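\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm,a4paper]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\title[Spaces of positive genus curves on hypersurfaces]{Singularities and Kodaira dimension of spaces of positive genus curves on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be a very general complex hypersurface of degree $d\geq3$, with $n\geq 7d+70$. We prove that the space of maps of degree $e\geq 70g$ from smooth curves of genus $g\geq 1$ to $X$ is an irreducible local complete intersection with terminal singularities. Terminal singularities were known when $n$ is exponential in $d$.

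We then show that, in large degree, the space of maps from a general curve of genus $g\geq2$ to $X$ is uniruled if $d^2\leq n$ and of general type if $d^2\geq n+2$.
\end{abstract}

\maketitle

\section*{Introduction}

Spaces of curves on a Fano hypersurface $X\subset\PP^n$ are a basic tool in the study of its birational geometry and of its points over function fields. When they have the expected dimension, their canonical classes are given by adjunction. To draw birational conclusions one must also control their singularities, and this is the harder problem.

Starr \cite{St} asked which singularities occur in genus $0$. For general $X$ of degree $d$ he proved that the stack of stable maps of degree $e$ has canonical singularities if $d+e\leq n$. He also found that the canonical class is usually big once $d^2\geq n+2$. By contrast, the genus $0$ spaces are rationally connected for $d^2+d+2\leq n$ \cite{HS}. See \cite{Be} for non-uniruledness results.

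\smallskip
In positive genus, Glas and Hase-Liu \cite{GH} proved by the circle method that the spaces of maps of large degree to \emph{any} smooth $X$ have terminal singularities, provided that
\[
n+1\ >\ 2^{d-2}(d-1)(4d^2-4d+3).
\]
This range does not reach $n\approx d^2$, where the canonical class changes sign. For general $X$ with $d\leq n-2$, Jovinelly, Lehmann and Riedl \cite{JLR} recently showed that a general deformation of a genus $g$ curve is free once its degree exceeds a quadratic function of $g$. That result concerns the general point of each component. Here we treat all points, with bounds linear in both $d$ and $g$.

For a smooth projective curve $C$, let $\Mor_e(C,X)$ be the scheme of maps of degree $e$, and let $\Mor(C,X,L)$ be the subscheme where $f^*\cO(1)\cong L$. Let $\cM_g(X,e)$ be the stack of maps of degree $e$ from smooth curves of genus $g$.

\begin{Thm}\label{T1}
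Let $d\geq3$ and $n\geq 7d+70$, and let $X\subset\PP^n$ be a very general hypersurface of degree $d$. Let $g\geq1$ and $e\geq70g$. For every smooth curve $C$ of genus $g$ and every line bundle $L$ of degree $e$ on it, the spaces
\[
\Mor(C,X,L),\qquad \Mor_e(C,X),\qquad \cM_g(X,e)
\]
are irreducible local complete intersections of the expected dimension. They have terminal singularities and are locally factorial. Their singular loci have codimension greater than $3e$.
\end{Thm}

A linear bound on $n$ is the best one can ask for, since multiple covers of lines exceed the expected dimension when $n=d$ and $e$ is large. We have not optimised the constants. For $d\geq13$ the range of Theorem \ref{T1} includes both sides of $n=d^2-1$, and the birational type changes there.

\begin{Thm}\label{T2}
Let $X$ be as in Theorem \ref{T1}, let $g\geq2$, and let $e$ be sufficiently large.
\begin{enumerate}
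\item If $d^2\leq n$, then $\Mor_e(C,X)$ is uniruled for every $C$ of genus $g$, and so is $\cM_g(X,e)$.
\item If $d^2\geq n+2$, then $\Mor_e(C,X)$ is of general type for a general $C$ of genus $g$. If moreover $g\geq22$, then $\cM_g(X,e)$ is of general type.
\end{enumerate}
\end{Thm}

We do not decide the case $d^2=n+1$, the Kodaira dimension in genus $1$, or the last assertion for $g<22$.

\smallskip
The main new point is a lower bound for the rank of the \emph{quadratic} terms of the local equations, valid at every map. We obtain it by letting a map and its obstruction move with $X$, in the spirit of Clemens, Ein and Voisin \cite{Cl,Ei,Vo}. As in \cite{GH}, we pass to singularities by counting jets with exponential sums and applying Musta\c{t}\u{a}'s criterion. Our sums are quadratic Gauss sums, so we avoid the repeated Weyl differencing which costs a factor $2^d$.

\subsection*{Notation}
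We work over $\CC$. Throughout, $d\geq3$, $n\geq7d+70$ and $\iota:=n+1-d$. We put $V:=\CC^{n+1}$ and $X=\{F=0\}$, where $F\in\Sym^dV^*$ is very general. The $k$-th derivative $D^kF(u)$ is viewed as a symmetric $k$-linear form, or as a linear form on $\Sym^kV$. Singularities of a stack are those of a smooth atlas. Its birational properties are those of a smooth projective model of its coarse space.

\section{Quasimaps, obstruction covectors and the plan}

\subsection*{Quasimaps}
Let $L$ have degree $e\geq 2g-1$ on a curve $C$ of genus $g$. The space of quasimaps
\[
Q(C,L)\ :=\ \{[u]\in\PP(V\otimes H^0(L))\ :\ F(u)=0\in H^0(L^d)\}
\]
is cut out by $de+1-g$ equations of degree $d$. Its expected dimension is
\[
\delta(e)\ :=\ \iota e+n(1-g)-1 .
\]
The open subscheme where $u$ has no zeros is $\Mor(C,X,L)$. Letting $L$, or both $C$ and $L$, vary gives smooth-local equations for the other two spaces in Theorem \ref{T1}.

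\subsection*{Obstruction covectors}
Let $g\geq0$ and $e\geq\max(1,54g)$. Fix $[u]\in\Mor(C,X,L)$ and a point $x\in C$, and put
\[
R_j\ :=\ H^0\bigl(L((j-1)x)\bigr)\qquad (j\in\mathbb Z).
\]
Near $u$, the maps taking the same value at $x$ are the zeros of
\begin{equation}\label{cut}
V\otimes R_0\ \longrightarrow\ H^0(L^d(-x)),\qquad v\ \longmapsto\ F(u+v).
\end{equation}
An \emph{obstruction covector} is a nonzero $p\in H^0(L^d(-x))^*$ which kills $DF(u)(V\otimes R_0)$. Equivalently, $v=0$ is a critical point of $p(F(u+v))$. This kind of potential is familiar from the circle method and from the $p$-fields of Chang and Li \cite{CL}. An obstruction covector defines pairings
\[
B_j\ :\ (V\otimes R_{-j})\times(V\otimes R_j)\ \longrightarrow\ \CC,\qquad B_j(v,w):=p\bigl(D^2F(u)(v,w)\bigr).
\]
The Hessian of the potential is $B_0$. We write $K_j\subset V\otimes R_j$ for the annihilator of $V\otimes R_{-j}$.

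\subsection*{Results on singularities}
We use the following facts.
\begin{enumerate}
\item[(E)] Let $Z$ be cut out by $c$ equations in a smooth $S$-scheme. Suppose that the fibre through $z\in Z$ has codimension $c$ and a rational singularity at $z$. Then near $z$ the morphism $Z\to S$ is flat and its fibres have rational singularities. If $S$ has rational singularities, so does $Z$ near $z$ \cite{El}.
\item[(M)] A local complete intersection variety has rational singularities if and only if all its jet schemes are irreducible \cite{Mu}.
\item[(A)] Gorenstein singularities are rational if and only if they are canonical \cite[Corollary 5.24]{KM}. Let $Z$ be normal and Gorenstein, let $H$ be a normal Cartier divisor, and let $H'$ be an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor not containing $H$. Then $(Z,H+H')$ is purely log terminal near $H$ if and only if $(H,H'|_H)$ is klt \cite[Theorem 5.50]{KM}.
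\end{enumerate}

\subsection*{Plan of the proofs}
In Section \ref{S2} we show that $\rank B_0$ is more than twice the number of equations in \eqref{cut}. In Section \ref{S3} we show that such a bound forces mild singularities, and we deduce Theorem \ref{T1}.

For Theorem \ref{T2}, stable maps of positive genus are an inconvenient compactification, because contracted subcurves create extra components. In Section \ref{S4} we avoid these by degenerating $C$ to a union of two rational curves. This is why Section \ref{S2} allows $g=0$.

\section{Quadratic terms of the local equations}\label{S2}

Let $(C,x,L,u)$ be as above, with $e\geq\max(1,54g)$, and let $p$ be an obstruction covector. Put
\[
m:=\lceil e/3\rceil,\qquad a:=e-g-m .
\]
Then $a\geq2g$ and $m\geq g$. Hence $L((-a-1)x)$ has degree at least $2g-1$, and $\dim R_{-a}=m$.

\subsection{Two elementary lemmas}

\begin{lemm}\label{support}
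If $D$ is an effective divisor of degree at most $e-2g$, then $p$ does not kill $H^0(L^d(-x-D))$.
\end{lemm}

\begin{proof}
Since $H^1(L(-x-D))=0$, the restriction $R_0\to H^0(L(-x)|_D)$ is onto. Since $X$ is smooth, $DF(u):V\otimes L\to L^d$ is a surjection of bundles. Therefore
\[
H^0(L^d(-x))\ =\ DF(u)(V\otimes R_0)+H^0(L^d(-x-D)).
\]
The covector $p$ is nonzero and kills the first summand.
\end{proof}

\begin{lemm}\label{concave}
We have $\rank B_0\geq\rank B_a$.
\end{lemm}

\begin{proof}
We may assume $a>0$. As $a\geq2g$, there are $s_0,s_1\in H^0(\cO(ax))$ without common zeros. The base-point-free pencil trick gives an exact sequence
\begin{equation}\label{pencil}
0\ \longrightarrow\ R_{-a}\ \xrightarrow{(s_1,-s_0)}\ R_0^{\oplus2}\ \xrightarrow{(s_0,s_1)}\ R_a\ \longrightarrow\ 0 .
\end{equation}
Multiplication by $s_i$ takes $K_0$ to $K_a$. If $v\in V\otimes R_{-a}$ and $s_0v,s_1v\in K_0$, then $v$ annihilates $V\otimes(s_0R_0+s_1R_0)=V\otimes R_a$, so $v\in K_{-a}$. Thus
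\[
2\dim K_0\ \leq\ \dim K_{-a}+\dim K_a .
\]
Both $K_{-a}$ and $K_a$ have codimension $\rank B_a$, and $2\dim R_0=\dim R_{-a}+\dim R_a$ by \eqref{pencil}.
\end{proof}

\subsection{Moving the hypersurface}
The next lemma is where we use that $F$ is very general.

\begin{lemm}\label{move}
For every $G\in\Sym^dV^*$ there exist
\[
\dot u\in V\otimes H^0(L(4gx)),\qquad \dot p\in H^0\bigl(L^d(-(4g+1)x)\bigr)^*
\]
such that, for all $v,w\in K_{-a}$ and $b\in H^0(\cO((2a-4g)x))$,
\begin{equation}\label{star}
p\bigl(b\,D^2G(u)(v,w)\bigr)+p\bigl(b\,D^3F(u)(\dot u,v,w)\bigr)+\dot p\bigl(b\,D^2F(u)(v,w)\bigr)\ =\ 0 .
\end{equation}
\end{lemm}

\begin{proof}
For given $(g,e)$, consider all tuples $(C,x,L,u,p)$ with $u\in V\otimes H^0(L)$ and $p\in H^0(L^d(-x))^*$, subject to no equations. Let $T$ be a finite type atlas of their moduli stack. On $\Sym^dV^*\times T$, the pairing $B_a$ is a pairing of vector bundles. Stratify this scheme by finitely many smooth subvarieties on which $B_a$ has constant rank. By generic smoothness there is a dense open subset of $\Sym^dV^*$ over which each stratum is either empty or smooth. We take $F$ in these open sets for all $(g,e)$.

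Our tuple then has a deformation $(C_\eps,x_\eps,L_\eps,u_\eps,p_\eps)$ over $\CC[\eps]/\eps^2$ such that the pairing $B_{a,\eps}$ defined by $F+\eps G$ has constant rank. In particular,
\begin{equation}\label{const}
B_{a,\eps}\ \text{ vanishes on arbitrary lifts of elements of }K_{-a}\times K_a .
\end{equation}

We now trivialise the deformation of $(C,x,L)$ away from $x$. It is classified by $H^1(\cD)$, where $\cD$ is the sheaf of first order differential operators on $L$ with symbol in $T_C(-x)$. This sheaf is an extension of $T_C(-x)$ by $\cO_C$, so $H^1(\cD(4gx))=0$. Hence we can choose trivialisations on $C\smallsetminus x$ and near $x$ which differ by $1+\eps\theta$, where $\theta$ is a local section of $\cD(4gx)$. On every power of $L$, the operator $\theta$ lowers the order of vanishing at $x$ by at most $4g$.

In the trivialisation on $C\smallsetminus x$ this has two consequences.
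\begin{itemize}
\item A lift of $s\in H^0(L^k(jx))$ has the form $s+\eps\dot s$ with $\dot s\in H^0(L^k((j+4g)x))$.
\item If $s\in H^0(L^k((j-4g)x))$, then $s$ itself is a section of $L_\eps^k(jx_\eps)$.
\end{itemize}
So we can write $u_\eps=u+\eps\dot u$, and $p_\eps(s)=p(s)+\eps\dot p(s)$ for $s\in H^0(L^d(-(4g+1)x))$.

Let $v,w,b$ be as in the statement. Then $bw\in K_a$, since $B_a(v',bw)=B_a(w,bv')=0$ for all $v'\in V\otimes R_{-a}$. It lies in $V\otimes R_{a-4g}$, so it is its own lift. Choose a lift $v+\eps\dot v$ of $v$. The coefficient of $\eps$ in $B_{a,\eps}(v+\eps\dot v,bw)$ is the left side of \eqref{star} plus
\[
p\bigl(D^2F(u)(b\dot v,w)\bigr).
\]
This last term vanishes, because $b\dot v\in V\otimes R_a$ and $w\in K_{-a}$. Now \eqref{star} follows from \eqref{const}.
\end{proof}

\subsection{Key Lemma}
If $K_{-a}$ contains $\kappa$ pointwise independent vectors, then \eqref{star} imposes on the order of $\kappa^2e$ conditions. We show that its last two terms can account for only on the order of $ne$ of them.

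\begin{lemm}\label{key}
Every obstruction covector satisfies $\rank B_0\geq 2de+10\lceil e/3\rceil$.
\end{lemm}

\begin{proof}
Choose coordinates $z_0,\dots,z_n$ on $V$ so that the components $u_0,u_1$ of $u$ have no common zeros. Put
\[
V':=\{z_0=z_1=0\},\qquad K':=K_{-a}\cap(V'\otimes R_{-a}).
\]
Let $v_1,\dots,v_\kappa\in K'$ be a maximal family which is linearly independent over $\CC(C)$. Projection to some $\kappa$ coordinates is injective on $K'$, so $\dim K'\leq\kappa m$ and $\dim K_{-a}\leq(\kappa+2)m$. By Lemma \ref{concave},
\begin{equation}\label{rk}
\rank B_0\ \geq\ (n-1-\kappa)\,m .
\end{equation}

To bound $\kappa$, consider the line bundles
\[
N_1:=L((2g-1)x),\qquad N_2:=L^{-1}((2a-6g+1)x),\qquad J:=L(-(6g+1)x).
\]
Note that $N_1\otimes N_2=\cO((2a-4g)x)$. Let $W\subset\Sym^2V'\otimes H^0(J)$ be spanned by the products $b_2v_iv_j$ with $b_2\in H^0(N_2)$. By Riemann--Roch and $e\geq54g$, we have $h^0(N_2)\geq e-2m-9g+2\geq e/6$. The products $v_iv_j$ with $i\leq j$ are independent over $\CC(C)$, so
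\begin{equation}\label{low}
\dim W\ \geq\ \frac{\kappa(\kappa+1)}{2}\cdot\frac e6 .
\end{equation}

For $G\in\Sym^dV^*$ and $b_1\in H^0(N_1)$, define $\lambda_{G,b_1}\in W^*$ by
\[
\lambda_{G,b_1}(\omega)\ :=\ p\bigl(b_1\,D^2G(u)(\omega)\bigr).
\]
We claim that these functionals span $W^*$. Suppose that they all kill some $\omega\neq0$. Choose a quadratic form $q$ in $z_2,\dots,z_n$ such that $\alpha:=D^2q(\omega)\in H^0(J)$ is nonzero. If $h$ is a binary form of degree $d-2$ and $G=h(z_0,z_1)\,q$, then $D^2G(u)(\omega)=h(u_0,u_1)\,\alpha$, because $\omega$ involves only $V'$.

We have $H^1(N_1\otimes L^{i})=0$ for all $i\geq-1$. So by the pencil trick, the products $b_1h(u_0,u_1)$ span $H^0(N_1\otimes L^{d-2})$. Hence $p$ kills
\[
\alpha\cdot H^0(N_1\otimes L^{d-2})\ =\ H^0(L^d(-x-D)),\qquad D:=\operatorname{div}(\alpha)+(4g+1)x .
\]
As $\deg D=e-2g$, this contradicts Lemma \ref{support}. The claim follows.

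On the other hand, apply \eqref{star} with $b=b_1b_2$. It expresses $\lambda_{G,b_1}$ as the sum of
\begin{itemize}
\item a functional $\omega\mapsto p(D^3F(u)(y,\omega))$, where $y=-b_1\dot u\in V\otimes H^0(L^2((6g-1)x))$, and
\item a functional which factors through $D^2F(u):W\to H^0(L^{d-2}\otimes J)$.
\end{itemize}
The functionals of these two kinds form vector spaces which do not depend on $(G,b_1)$. Their dimensions are at most $(n+1)(2e+5g)$ and $(d-1)e$, respectively. Since $5g\leq e/10$, the claim and \eqref{low} give
\[
\kappa^2\ \leq\ 12\Bigl(\tfrac{21}{10}(n+1)+d-1\Bigr)\ \leq\ 28n .
\]
Thus $\kappa\leq\sqrt{28n}\leq n/7+49$, and $n-1-\kappa\geq 6n/7-50\geq 6d+10$. Now \eqref{rk} proves the lemma.
\end{proof}

\section{Jets and terminal singularities}\label{S3}

\subsection{A criterion in terms of Hessians}

\begin{lemm}\label{crit}
Let $A$ be smooth, let $Z$ be the zero scheme of $\Phi:A\to\CC^c$, and let $z\in Z$ and $t\geq1$. Suppose that for every nonzero $p\in(\CC^c)^*$ with $d(p\circ\Phi)(z)=0$, the Hessian of $p\circ\Phi$ at $z$ has rank at least $2c+t$. Then the following hold near $z$.
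\begin{enumerate}
\item $Z$ has codimension $c$ and rational singularities.
\item The singular locus of $Z$ has codimension greater than $t$ in $Z$.
\item Let $t\geq2s+1$, and let $\xi_1,\dots,\xi_s$ be functions vanishing at $z$ with independent differentials on $T_zZ$. Then their zero scheme in $Z$ has codimension $s$ and rational singularities.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider the pairs $(y,[p])\in A\times\PP^{c-1}$ with $d(p\circ\Phi)(y)=0$. Near any such pair with $y=z$, the fibres over $\PP^{c-1}$ have codimension at least $2c+t$ in $A$. So near $z$ the critical locus of $\Phi$ has dimension at most $\dim A-c-t-1$. This proves (2), and shows that $Z$ is a reduced complete intersection of codimension $c$.

For (1), let $h$ be the corank of $d\Phi(z)$. We may assume $h>0$. After a linear change of the equations, $c-h$ of them define a smooth germ, of dimension $N$ say, and the other $h$ vanish to second order at $z$. Let $q_1,\dots,q_h$ be the quadratic parts of the latter on the tangent space of this germ. Restriction to a hyperplane lowers the rank of a quadratic form by at most $2$. So every nonzero combination of the $q_i$ has rank at least $2h+1$. By the first paragraph, $Y:=\{q=0\}\subset\CC^N$ is a reduced complete intersection. Hence it is the tangent cone of $Z$ at $z$.

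Fix $k\geq1$, and let $Y_k$ be the scheme of solutions of $q=0$ modulo $\eps^k$. Spread out and reduce to a finite field $\FF_r$ of odd characteristic over whose algebraic closure the rank condition still holds. Let $\psi$ be the character of $\FF_r[\eps]/\eps^k$ obtained by applying a nontrivial additive character to the coefficient of $\eps^{k-1}$. Then
\[
\#Y_k(\FF_r)\ =\ r^{-hk}\sum_{p\in(\FF_r[\eps]/\eps^k)^h}\ \ \sum_{v\in(\FF_r[\eps]/\eps^k)^N}\psi\Bigl(\sum_i p_iq_i(v)\Bigr).
\]
The term $p=0$ contributes $r^{(N-h)k}$.

For $1\leq j\leq k$ there are fewer than $r^{hj}$ vectors $p=\eps^{k-j}p'$ with $p'\not\equiv0\bmod\eps$. For such a vector, the matrix of $\sum p_i'q_i$ has at least $2h+1$ elementary divisors which are units. So the inner sum is the Gauss sum of a quadratic form over $\FF_r$ of rank at least $j(2h+1)$, and its absolute value is at most $r^{Nk-j(2h+1)/2}$. Therefore
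\[
\#Y_k(\FF_r)\ =\ r^{(N-h)k}\bigl(1+O(r^{-1/2})\bigr),
\]
and the same holds over all finite extensions. Every component of $Y_k$ has dimension at least $(N-h)k$. By the Lang--Weil estimates, $Y_k$ is geometrically irreducible. This holds for all reductions in a dense open set, hence also over $\CC$.

By (M), $Y$ has rational singularities. Applying (E) to the deformation of $Z$ to its tangent cone proves (1).

For (3), apply (1) to $(\Phi,\xi_1,\dots,\xi_s)$. By the independence assumption, a combination of these $c+s$ functions which is critical at $z$ does not involve the $\xi_i$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{pfT1}
We first prove the local statements for $g\geq1$ and $e\geq54g$. Smooth-locally, each of the three spaces is the zero scheme $Z$ of $F(u)$ on a smooth space of triples $(C,L,u)$. The number of equations is $c=de+1-g\leq de$.

Suppose that $0\neq p\in H^0(L^d)^*$ and that $p\circ F$ is critical at a point of $Z$. Choose any $x\in C$. The covector $p$ does not factor through evaluation at $x$, since $DF(u)$ is onto at $x$. So it restricts to an obstruction covector. The Hessian of $p\circ F$ restricts to $B_0$ on $V\otimes R_0$. By Lemma \ref{key}, the hypothesis of Lemma \ref{crit} holds at every point of $Z$ with $t=3e$.

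Thus $Z$ is a local complete intersection of the expected dimension with canonical singularities, and its singular locus has codimension greater than $3e$. In particular it is regular in codimension $3$, hence locally factorial by \cite[XI, Corollaire 3.14]{SGA}.

Let $E$ be an exceptional divisor over $Z$, and let $z$ be a smooth point of its centre. There is a function $\xi$ near $z$ which vanishes on the centre and has $d\xi\neq0$ on $T_zZ$. By Lemma \ref{crit}(3) and (A), the pair $(Z,\{\xi=0\})$ is purely log terminal near $z$. So the log discrepancy of $E$ over $Z$ is greater than $\ord_E\xi\geq1$. Hence $Z$ is terminal.

\smallskip
Now let $e\geq70g$. A quasimap in $Q(C,L)$ with base divisor $D$ of degree $j\geq1$ is determined by $D$ and a point of $\Mor(C,X,L(-D))$. If $e-j\geq54g$, these quasimaps form a set of dimension at most $\delta(e-j)+j\leq\delta(e)-2$. Otherwise $h^0(L(-D))\leq54g$, and the dimension is at most
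\[
e+54(n+1)g\ \leq\ e+59ng\ \leq\ \delta(e)-2 .
\]
The last inequality uses $(n-d)e\geq60ng$. So $Q(C,L)$ is a complete intersection of dimension $\delta(e)$, and the complement of $\Mor(C,X,L)$ in it has codimension at least $2$.

By Serre's criterion $Q(C,L)$ is normal. As a complete intersection of positive dimension it is connected, and hence irreducible. Finally, $\Mor_e(C,X)$ and $\cM_g(X,e)$ are flat over $\operatorname{Pic}^e(C)$ and the universal Picard stack, respectively, with irreducible fibres. So they are irreducible too. \qed

\section{The Kodaira dimension}\label{S4}

\subsection{The uniruled case}
By Section \ref{pfT1}, $Q(C,L)$ is a normal complete intersection. Its canonical bundle is
\[
\cO\bigl((d^2-n-1)e+\iota(g-1)\bigr).
\]
If $d^2\leq n$ and $e$ is large, this is negative on a general linear section of dimension one, which lies in the smooth locus. So $Q(C,L)$ is uniruled by \cite{MM}. Since this holds for every $(C,L)$, Theorem \ref{T2}(1) follows.

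\subsection{An auxiliary result on rational curves}
The stack $\overline\cM:=\overline\cM_{0,0}(X,e)$ is irreducible, and its general point is an embedded smooth curve \cite{HRS,RY}. Let $M_e$ be its coarse space. In the next proof, the gluing along one-point evaluation maps follows \cite{HRS}. The use of inversion of adjunction for the coarse space was proposed in \cite{St}.

\begin{prop}\label{rat}
If $(d^2-n-1)e>\iota$, then $M_e$ is of general type.
\end{prop}

\begin{proof}
\emph{The stack has canonical singularities.}
Let $f:C\to X$ be a point of $\overline\cM$. Order the components $C_1,\dots,C_k$ so that each $C_j$ with $j\geq2$ meets the union of the earlier ones in a single point $x_j$. Let $x_1\in C_1$ be a smooth point. Put $Z_0:=X$ and
\[
Z_j\ :=\ \Mor(C_1\cup\dots\cup C_j,X)\ =\ Z_{j-1}\times_X\Mor(C_j,X),
\]
all considered near $f$. If $C_j$ is contracted, then $Z_j=Z_{j-1}$.

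If $f$ has degree $e_j>0$ on $C_j$, then $Z_j$ is cut out by $de_j$ equations in a smooth $Z_{j-1}$-scheme, and the fibre through $f$ is given by \eqref{cut}. By Lemma \ref{key}, this fibre satisfies the hypothesis of Lemma \ref{crit} with $t=10$. By (E) and induction, $Z_k=\Mor(C,X)$ has the expected dimension and rational singularities at $f$.

Now $\overline\cM$ is cut out by $de+1$ equations in $\overline\cM_{0,0}(\PP^n,e)$, which is smooth over the stack of prestable curves. Its fibre over $C$ is $Z_k$ near $f$. So $\overline\cM$ is a local complete intersection with canonical singularities, by (E) and (A).

\smallskip
\emph{The coarse space has canonical singularities.}
\'Etale locally at $f$ it is $U/\Gamma$, where $U$ is a chart of $\overline\cM$ and $\Gamma=\operatorname{Aut}(f)$. Let $1\neq\gamma\in\Gamma$. We construct two eigenfunctions of $\gamma$ whose product defines a log canonical divisor.

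Let $\Lambda$ be a general hyperplane. By stability, $\gamma$ is not the identity on the union of the non-contracted components. So it has an orbit $y_1,\dots,y_\ell$ in $f^{-1}(\Lambda)$ with $\ell\geq2$, which we list in cyclic order. These points have a common image $o\in\Lambda$. Following them as $f$ varies gives morphisms $o_i:U\to\Lambda$, which $\gamma$ permutes cyclically.

Let $\zeta$ be a primitive $\ell$-th root of unity. For functions $\phi,\phi'$ on $\Lambda$ vanishing at $o$, put
\[
\xi:=\sum_i\zeta^{i}\,\phi\circ o_i,\qquad \xi':=\sum_i\zeta^{-i}\,\phi'\circ o_i .
\]
These are eigenfunctions of $\gamma$ with nontrivial, mutually inverse eigenvalues.

Let $C_j$ be the last component containing some $y_i$, say $y_{i_0}$. Write $f|_{C_j}=f'\circ\pi$, where $f'$ is birational onto its image, of degree $e'$, and $\pi:C_j\to\PP^1$ is finite. The $y_i$ on $C_j$ lie in one fibre of $\pi$, so there are at most $\deg\pi$ of them.

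The bundle $f'^*T_X$ has degree $\iota e'$. Its summands have degree at most $2e'$, since $\Omega_X(2)$ is globally generated. So at least three summands have positive degree, and their pullbacks have degree at least $\deg\pi$. Each of these pullbacks has a section which is nonzero at $y_{i_0}$ and vanishes at $x_j$ and at the other $y_i\in C_j$. Under $do_{i_0}$, these sections span a subspace of $T_o\Lambda$ of dimension at least $2$. Choose $d\phi$ and $d\phi'$ independent on it.

Then $d\xi$ and $d\xi'$ are independent on the tangent space $H^0(C_j,f^*T_X(-x_j))$ of the fibre of $Z_j\to Z_{j-1}$. Repeat the first step, using Lemma \ref{crit}(3) at stage $j$. It shows that $\{\xi=0\}$ and $\{\xi=\xi'=0\}$ have codimensions $1$ and $2$ in $U$, and have rational singularities at $f$. Two applications of (A) show that $(U,\{\xi=0\}+(1-\eta)\{\xi'=0\})$ is purely log terminal near $f$ for all rational $0<\eta<1$. Hence $(U,\{\xi\xi'=0\})$ is log canonical near $f$.

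Let $E$ be a divisor over $U$ whose centre contains $f$. Suppose that its inertia group in $\Gamma$ has order $r>1$, and take $\gamma$ to be a generator. Then $\xi$ vanishes along $E$. Since $\xi\xi'$ is $\gamma$-invariant, $\ord_E(\xi\xi')$ is a positive multiple of $r$. So the log discrepancy of $E$ over $U$ is at least $r$. In particular $U\to U/\Gamma$ is \'etale in codimension one. Passing to the quotient then divides the log discrepancy of $E$ by $r$, and the result is at least $1$. For $r=1$ the same holds by the first step. So $M_e$ is canonical.

\smallskip
\emph{The canonical class is big.}
Let $H$ be the class of the maps meeting a linear space of codimension $2$. Let $\Delta_i$ be the boundary divisor of degree splitting $(i,e-i)$. By \cite{Pa,St},
\[
K_{\overline\cM}\ =\ \frac{(d^2-n-1)e-\iota}{2e}\,H\ +\ \sum_{1\leq i\leq e/2}\Bigl(\frac{\iota\, i(e-i)}{2e}-2\Bigr)\Delta_i .
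\]
The class $H$ is big, being the pullback of an ample class under the generically finite map to the Chow variety. Its coefficient is positive, and the boundary coefficients are at least $\iota/4-2\geq0$.
\end{proof}

\subsection{Maps from a binary curve}
Assume now that $d^2\geq n+2$ and $g\geq2$. Let $C_0$ be a union of two copies of $\PP^1$ meeting transversally in $g+1$ points. It is a stable curve of genus $g$. Write $e=e_1+e_2$ with $|e_1-e_2|\leq1$. For large $e$, both $M_{e_1}$ and $M_{e_2}$ are of general type by Proposition \ref{rat}.

Let $U_i\subset\Mor_{e_i}(\PP^1,X)$ be the open set of embeddings $f$ with $H^1(f^*T_X\otimes\cO_{\PP^1}(-g-1))=0$. It is nonempty for large $e$. Indeed, $X$ is rationally connected and covered by free lines, so we can attach free lines to a high degree cover of a very free curve and take a general smoothing \cite[II.3 and II.7]{Ko}. As $\Mor_{e_i}(\PP^1,X)$ is irreducible, $U_i$ is dense in it.

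Evaluation at the nodes defines smooth morphisms $U_i\to X^{g+1}$. So $U_1\times_{X^{g+1}}U_2$ is a nonempty open subscheme of $\Mor_e(C_0,X)$. Let $P$ be one of its components.

\begin{lemm}\label{binary}
For large $e$, the variety $P$ is of general type.
\end{lemm}

\begin{proof}
The projections $P\to U_i$ are smooth, so $P$ dominates both $M_{e_1}$ and $M_{e_2}$. For large $e$ their fibres have dimension greater than $3$. Hence at a general point of $P$ the two image curves are distinct, and they meet in a finite set. The nodes map to this set, and a parametrisation of a smooth rational curve is determined by the images of three points. As $g+1\geq3$, the morphism $P\to M_{e_1}\times M_{e_2}$ is generically finite onto its image.

So the components of the general fibres of $P\to M_{e_1}$ map generically finitely onto subvarieties of $M_{e_2}$, and these subvarieties cover a dense subset. A general member of a covering family in a variety of general type is of general type. Thus both the base of $P\to M_{e_1}$ and the components of its general fibre are of general type. The Kodaira dimension is additive over a base of general type \cite{Vi}. Applying this to the Stein factorisation of a projective model proves the lemma.
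\end{proof}

\subsection{Proof of Theorem \ref{T2}(2)}
Over a dense open subset of a versal deformation space of $C_0$, the varieties $\Mor_e(C,X)$ admit a smooth family of projective models, with constant plurigenera. Let $S$ be a smooth curve through the origin which meets this open subset, and let $\mathcal C\to S$ be the corresponding smoothing. Shrink $S$ so that $C_0$ is the only singular fibre.

By Theorem \ref{T1}, the relative scheme $\Mor_e(\mathcal C/S,X)$ is flat with irreducible fibres over $S\smallsetminus0$. At a point $f\in P$ we have $H^1(C_0,f^*T_X)=0$ by the definition of the $U_i$. So the relative scheme is smooth over $S$ along $P$, and $P$ lies in the closure of the part over $S\smallsetminus0$. Compactify this closure to an irreducible variety which is projective over $S$. One component of its special fibre is birational to $P$.

In such a family, the $k$-th plurigenera of the components of the special fibre add up to at most the $k$-th plurigenus of the general fibre, for every $k\geq1$ \cite{Ta}. Here plurigenera are those of smooth projective models. By Lemma \ref{binary}, $\Mor_e(C,X)$ is therefore of general type for general $C$.

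For $g\geq22$ the moduli space $M_g$ is of general type \cite{HM,EH,FJP}. The general fibre of $\cM_g(X,e)\to\cM_g$ is $\Mor_e(C,X)$, so the last assertion follows from \cite{Vi}. \qed

\begin{thebibliography}{HRS}

\bibitem[Be]{Be} R. Beheshti, \emph{Non-uniruledness results for spaces of rational curves in hypersurfaces}, Algebra Number Theory 6 (2012), 669--687.

\bibitem[CL]{CL} H.-L. Chang and J. Li, \emph{Gromov--Witten invariants of stable maps with fields}, Int. Math. Res. Not. (2012), 4163--4217.

\bibitem[Cl]{Cl} H. Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 629--636.

\bibitem[Ei]{Ei} L. Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. 94 (1988), 163--169.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. 90 (1987), 359--387.

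\bibitem[El]{El} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978), 139--147.

\bibitem[FJP]{FJP} G. Farkas, D. Jensen and S. Payne, \emph{The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$}, arXiv:2005.00622.

\bibitem[GH]{GH} J. Glas and M. Hase-Liu, \emph{Terminal singularities of the moduli space of curves on low degree hypersurfaces and the circle method}, arXiv:2412.14923.

\bibitem[HM]{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982), 23--88.

\bibitem[HRS]{HRS} J. Harris, M. Roth and J. Starr, \emph{Rational curves on hypersurfaces of low degree}, J. Reine Angew. Math. 571 (2004), 73--106.

\bibitem[HS]{HS} J. Harris and J. Starr, \emph{Rational curves on hypersurfaces of low degree, II}, Compos. Math. 141 (2005), 35--92.

\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Finding large families of rational curves through Bend-and-Break}, arXiv:2608.27696.

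\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[MM]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986), 65--69.

\bibitem[Mu]{Mu} M. Musta\c{t}\u{a}, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001), 397--424.

\bibitem[Pa]{Pa} R. Pandharipande, \emph{The canonical class of $\overline M_{0,n}(\PP^r,d)$ and enumerative geometry}, Int. Math. Res. Not. (1997), 173--186.

\bibitem[RY]{RY} E. Riedl and D. Yang, \emph{Kontsevich spaces of rational curves on Fano hypersurfaces}, J. Reine Angew. Math. 748 (2019), 207--225.

\bibitem[SGA]{SGA} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

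\bibitem[St]{St} J. Starr, \emph{The Kodaira dimension of spaces of rational curves on low degree hypersurfaces}, arXiv:math/0305432.

\bibitem[Ta]{Ta} S. Takayama, \emph{On the invariance and the lower semi-continuity of plurigenera of algebraic varieties}, J. Algebraic Geom. 16 (2007), 1--18.

\bibitem[Vi]{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983), 329--353.

\bibitem[Vo]{Vo} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996), 200--213.

\end{thebibliography}

\end{document}
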